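\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{property}[prop]{Property}
\newtheorem{fact}[prop]{Fact}
\newenvironment{rem}{\noindent\textsl{Remark.}}{}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bX}{\mathbf X}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}

\title{Monopole Growth and Connected Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a closed 4-manifold and a non-separating hypersurface, we define a number (the ``growth'') which measures the largest eigenvalue of the endomorphism whose trace is the Seiberg--Witten invariant. The trace vanishes on connected sums, but the growth survives. We deduce that the adjunction inequality and the scalar curvature estimate of Seiberg--Witten theory hold on a connected sum of \emph{any number} of symplectic 4-manifolds, provided that each has a finite cover with $b_1>0$ and $b^+\ge 2$. In particular we compute the Yamabe invariant of every connected sum of irregular surfaces of general type, and we find exotic smooth structures which survive arbitrarily long connected sums.
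\end{abstract}

\tableofcontents

\section{Introduction}

The Seiberg--Witten invariant of a connected sum of two 4-manifolds with $b^+>0$ is zero. Its stable cohomotopy refinement sees a little further, and under congruence conditions it detects sums of up to four symplectic manifolds. We show that when the summands have $b_1>0$, possibly after passing to finite covers, neither a bound on their number nor a congruence condition is needed. For such a sum $Z=X_1\#\cdots\#X_n$ of symplectic manifolds with $b^+\ge2$:
\begin{itemize}
\item Every connected surface $\Sigma\subset Z$ of genus $g\ge1$ with $\Sigma^2\ge0$ satisfies $2g-2\ge\Sigma^2+\sum_i|K_{X_i}\cdot\Sigma|$. (See Theorem \ref{thm:adj}.)
\item If the $X_i$ are minimal surfaces of general type, the Yamabe invariant of $Z$ is $-4\pi\sqrt{2\sum_i c_1^2(X_i)}$. (See Theorem \ref{thm:yamabe}.)
\item If one summand has $b_1>0$ and contains a Gompf nucleus, then $Z$ has infinitely many smooth structures. (See Theorem \ref{thm:exotic}.)
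\end{itemize}
All three follow from a single inequality, Theorem \ref{thm:main}.

The hypothesis on $b_1$ is essential to the method. We prove nothing about sums with a simply connected summand of positive $b^+$, and nothing about the Khovanov skein modules which motivate the question.

{\bf Note:} Manifolds are smooth and oriented. They are closed and connected unless the context says otherwise, and cohomology has real coefficients. We identify a surface with its Poincar\'e dual.

\subsection{Structure of the paper}

The rest of the introduction explains the motivation (\S\ref{ss:mot}), states the main theorem (\S\ref{ss:main}), lists the formal properties of growth (\S\ref{ss:props}), gives the applications (\S\ref{ss:apps}) and discusses earlier work (\S\ref{ss:earlier}).

In \S\ref{sec:cost} we study the curvature functional which appears in the main theorem. In \S\ref{sec:growth} we recall what we need from monopole Floer homology, define growth, and establish its two algebraic properties. Its geometric property is proved in \S\ref{sec:curv}. The main theorem is assembled in \S\ref{sec:proof}, and the applications are derived in \S\ref{sec:apps}. The appendix contains an estimate on cylindrical ends.

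\subsection{Motivation}\label{ss:mot}

Morrison and Walker \cite{MW} introduced the blob complex with the aim of building invariants of 4-manifolds out of purely local data. Their motivating example, Khovanov homology, led to the skein lasagna modules of \cite{MWW}. These bound the genus of surfaces and detect exotic manifolds with boundary \cite{RW}. One would like to know how much of gauge theory a local invariant can see on a \emph{closed} manifold.

There is an immediate test. Skein lasagna modules are multiplicative under connected sum \cite{MN}, and the genus bounds which they give are additive \cite{RW}. So a theory of this kind can reproduce the Seiberg--Witten genus bounds of $X$ only if those bounds persist in $X\#\cdots\#X$, for any number of summands. Gauge theory has given no reason to expect this. Theorem \ref{thm:adj} says that the test is passed when $b_1>0$.

The proof starts from the situation which led to the blob complex, that of a manifold glued to itself. Cut $X$ along a non-separating hypersurface $Y$ to get a cobordism $W$ from $Y$ to $Y$. The invariant of $X$ is the trace of the endomorphism induced by $W$. As in \cite{MW}, the trouble is that taking a trace destroys information. On a connected sum the eigenvalues of the endomorphism are still there, but they cancel in pairs.

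We therefore keep the eigenvalues. A non-zero eigenvalue produces monopoles on $N$ consecutive copies of $W$, for every $N$. The two ends contribute a bounded error to any estimate, and this error disappears when we divide by $N$.

\subsection{The main theorem}\label{ss:main}

Let $X$ be a 4-manifold with $b^+\ge2$. A class $c\in H^2(X)$ is an \emph{odd basic class} if $c^2=2\chi(X)+3\,\mathrm{sign}(X)$ and the sum of $\SW(X,\ft)$, over the spin$^c$ structures $\ft$ with real Chern class $c$, is odd.

\begin{defn}
A pair $(X,c)$, with $c\in H^2(X)$, is \emph{irregular} if $X$ has a finite cover with $b_1>0$ and $b^+\ge2$ on which $c$ pulls back to an odd basic class.
\end{defn}

If $X$ is symplectic and has a finite cover with $b_1>0$ and $b^+\ge2$, then $(X,\pm K_X)$ is irregular. Indeed, by Taubes's theorems \cite{T94,T95}, the canonical spin$^c$ structure of the cover has invariant $\pm1$, and every other one with the same real Chern class has invariant zero. Examples include products of curves of positive genus, and all surfaces of general type which have a finite cover with $b_1>0$.

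For a metric $g$ with scalar curvature $s$ and a closed 2-form $\omega$ on a 4-manifold $Z$, put
\[
\sigma(g,\omega)=\max\{\,0,\ 4\sqrt2\,\pi\,|\omega^+|-s\,\}.
\]
The \emph{cost} of a class $a\in H^2(Z)$ is
\[
I(Z,a)=\inf_{g,\ [\omega]=a}\ \frac1{32\pi^2}\int_Z\sigma(g,\omega)^2 .
\]

\begin{thm}\label{thm:main}
Let $(X_1,c_1),\dots,(X_n,c_n)$ be irregular pairs, with $n\ge1$. Let
\[
Z=X_1\#\cdots\#X_n\ \#\ k\CPb\ \#\ l(S^1\times S^3),\qquad c=\sum_i c_i+\sum_j\pm E_j ,
\]
where the $E_j$ are the exceptional classes and the signs are arbitrary. Then
\begin{equation}\label{eq:main}
I(Z,a)\ \ge\ (c+a)^2\qquad\text{for all }a\in H^2(Z).
\end{equation}
In particular, every metric on $Z$ satisfies
\begin{equation}\label{eq:scal}
\int_Z s_-^2\ \ge\ 32\pi^2\,(c^+)^2 ,
\end{equation}
where $s_-=\max\{0,-s\}$ and $c^+$ is the self-dual part of $c$.
\end{thm}

To get \eqref{eq:scal} from \eqref{eq:main}, let $\omega$ be the anti-self-dual harmonic form representing $c^+-c$.

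\subsection{Formal properties}\label{ss:props}

Call a closed 2-form on a 3-manifold \emph{non-integral} if, on each component, its class is not in the image of integral cohomology. A \emph{cut} $\bX=(X,Y,\ell,\omega)$ consists of
\begin{itemize}
\item a 4-manifold $X$ and a connected hypersurface $Y\subset X$;
\item an embedded loop $\ell$ meeting $Y$ once, transversely; and
\item a closed 2-form $\omega$ which vanishes near $\ell$ and which, on a collar of $Y$, is the pullback of a non-integral form on $Y$.
\end{itemize}
Two cuts have a \emph{circle sum} $\bX_1\natural\bX_2$. Remove thin neighborhoods $S^1\times B^3$ of the loops and glue along $S^1\times S^2$, matching the 2-sphere fibers and the directions of the loops. The new hypersurface is $Y_1\#Y_2$, the new form is $\omega_1+\omega_2$, and the new loop is $S^1\times\mathrm{pt}$.

In \S\ref{sec:growth} we define the \emph{growth} $\gr(\bX)\in\R\cup\{-\infty\}$. It has the following properties.

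\begin{property}[Detection]\label{p:det}
Suppose that $b^+(X)\ge2$ and that $c$ is an odd basic class. Suppose that $c'\cdot[\omega]\ne c\cdot[\omega]$ whenever $c'\neq c$ is the real Chern class of a spin$^c$ structure with non-zero invariant. Then
\[
\gr(\bX)\ge(c+[\omega])^2 .
\]
\end{property}

\begin{property}[Circle sums]\label{p:sum}
$\gr(\bX_1\natural\bX_2)\ge\gr(\bX_1)+\gr(\bX_2)$.
\end{property}

\begin{property}[Curvature]\label{p:curv}
For every cut, $\gr(\bX)\le I(X,[\omega])$.
\end{property}

Properties \ref{p:det} and \ref{p:sum} are established in \S\ref{ss:alg}, and Property \ref{p:curv} in \S\ref{sec:curv}. The proof of Theorem \ref{thm:main} uses nothing else about growth.

\subsection{Applications}\label{ss:apps}

\begin{thm}[Adjunction inequality]\label{thm:adj}
Let $Z$ and $c$ be as in Theorem \ref{thm:main}. If $\Sigma\subset Z$ is a connected embedded surface of genus $g$ with $\Sigma^2\ge0$, then
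\[
\max\{2g-2,\,0\}\ \ge\ \Sigma^2+|c\cdot\Sigma| .
\]
\end{thm}

So $Z$ contains no sphere of positive square, and never splits off $\mathbb{CP}^2$ or $S^2\times S^2$.

The inequality is sharp. Suppose that the $X_i$ are symplectic with $c_i=K_{X_i}$, and take a disjoint union of symplectic surfaces in the $X_i$, each of positive genus and non-negative square. Summing the inequality over components shows that this union minimizes $\sum\max\{2g-2,0\}$ among the homologous surfaces in $Z$ whose components have non-negative square.

\begin{thm}[Yamabe invariants]\label{thm:yamabe}
Let $M_1,\dots,M_n$ be minimal complex surfaces of general type, each having a finite cover with $b_1>0$. The Yamabe invariant of $Z=M_1\#\cdots\#M_n\#k\CPb\#l(S^1\times S^3)$ is
\[
-4\pi\sqrt{2\textstyle\sum_i c_1^2(M_i)} .
\]
If $4(n-1+l)+k>\frac23\sum_i c_1^2(M_i)$, then $Z$ has no Einstein metric.
\end{thm}

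\begin{thm}[Exotic structures]\label{thm:exotic}
Let $Z$ be as in Theorem \ref{thm:main}. Suppose that $X_1$ itself has $b_1>0$, $b^+\ge2$ and an odd basic class, and that it contains the Gompf nucleus $N(2)$. Then infinitely many pairwise non-diffeomorphic manifolds are homeomorphic to $Z$.
\end{thm}

For example, $X_1$ can be the fiber sum of a K3 surface with $T^4$.

\subsection{Earlier work}\label{ss:earlier}

For one summand, the adjunction inequality goes back to Kronheimer and Mrowka \cite{KM94}, and the curvature estimate with its consequences to LeBrun \cite{L96}. Bauer and Furuta's refinement \cite{BF,B} detects certain sums of two, three or four manifolds with $b_1=0$ and $b^+\equiv3\pmod4$. Ishida and LeBrun \cite{IL} used it to compute the Yamabe invariants of those sums. Ishida and Sasahira \cite{IS} allowed $b_1>0$, again with congruence conditions and a bounded number of summands. When $b_1=0$ and $b^+>0$ the refined invariant is nilpotent under connected sum \cite{FKM}. Our deductions in \S\ref{sec:apps} follow the pattern of \cite{KM94,L96,IL}; what is new is Theorem \ref{thm:main}.

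Formulas expressing a closed 4-manifold invariant as a trace appear in \cite{LRS,Z}, among other places. Kotschick, Morgan and Taubes \cite{KMT} applied finite covers to connected sums. Gadgil \cite{G} took limits of Floer homology along the end of an open manifold. Levine, Lidman and Piccirillo \cite{LLP} extracted invariants other than the trace from the Floer homology of non-separating hypersurfaces. We depend on the connected sum formula of Kutluhan, Lee and Taubes \cite{KLT}, and on the surgery construction of Gromov and Lawson \cite{GL} in the form given by Petean and Yun \cite{PY}.

\section{The cost of a class}\label{sec:cost}

In this section manifolds may be disconnected. Cost is clearly additive over components.

\begin{lem}\label{lem:basic}
\mbox{}
\begin{enumerate}
\item $I(Z,a)$ is upper semicontinuous in $a$.
\item If $p:\tilde Z\to Z$ is a $d$-fold cover, then $I(\tilde Z,p^*a)\le d\,I(Z,a)$.
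\item $I(\CPb,a)=0$ for all $a$, and $I(S^1\times S^3,0)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), fix $g$ and $\omega$ and add small harmonic forms to $\omega$. For (2), pull back $g$ and $\omega$. For (3), use metrics of positive scalar curvature, and note that every harmonic 2-form on $\CPb$ is anti-self-dual.
\end{proof}

Let $S\subset Z$ be either a pair of points or a loop which is non-zero in $H_1(Z;\R)$, and let $Z'$ be the result of surgery on $S$. In both cases $H^2(Z,S)\to H^2(Z)$ is an isomorphism. So we can represent a class $a$ by a form vanishing near $S$, and extend that form by zero to get a well-defined class on $Z'$. This preserves intersection numbers, and we call the new class $a$ as well.

\begin{lem}[Surgery]\label{lem:surgery}
$I(Z',a)\le I(Z,a)$.
\end{lem}

\begin{proof}
Fix $g$, and a form $\omega$ representing $a$. Near $S$ write $\omega=d\beta$. Let $\chi_\epsilon$ be a cutoff function equal to 1 within distance $\epsilon$ of $S$, supported within distance $2\epsilon$, and with $|d\chi_\epsilon|=O(1/\epsilon)$. The form $\omega_\epsilon=\omega-d(\chi_\epsilon\beta)$ vanishes near $S$. Since $S$ has codimension at least 3,
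\[
\|\omega_\epsilon-\omega\|^2_{L^2}=O(\epsilon^{-2}\epsilon^3)\to0 .
\]
As $\sigma$ is pointwise Lipschitz in $\omega$, we may assume that $\omega$ vanishes on a neighborhood of $S$.

A surgery of codimension at least 3 can be carried out inside an arbitrarily small neighborhood of $S$, leaving $g$ unchanged elsewhere, so that the new region has scalar curvature at least $\min s-1$ and arbitrarily small volume \cite{GL,PY}. On the new region $\omega=0$ and $\sigma=s_-$. Its contribution to $\int\sigma^2$ is therefore as small as we like.
\end{proof}

\section{Growth}\label{sec:growth}

\subsection{Monopoles with a non-exact perturbation}\label{ss:floer}

We use the conventions of \cite{KM07} for spinors and for Clifford multiplication $\rho$. Given a closed real 2-form $\omega$ and a spin$^c$ connection $A$, put
\[
\theta_A=\tfrac{i}{2\pi}F_{A^t}+\omega .
\]
This is a real closed form representing $c_1(\ft)+[\omega]$. The equations are
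\begin{equation}\label{eq:sw}
D_A^+\Phi=0,\qquad \rho(-\pi i\,\theta_A^+)=(\Phi\Phi^*)_0 .
\end{equation}
The \emph{charge} of a solution is $\int\theta_A\wedge\theta_A$. On a closed manifold it equals $(c_1(\ft)+[\omega])^2$. On a manifold with cylindrical ends it is $-\pi^{-2}$ times the topological energy, up to terms which depend only on the limiting critical points.

Let $\Lambda$ be the field of series $\sum_j T^{e_j}$ with coefficients in $\Z/2$ and real exponents $e_j\to-\infty$. The \emph{degree} of a non-zero series is its largest exponent, and $\deg0=-\infty$. Degree extends to the algebraic closure $\overline\Lambda$, with
\[
\deg(xy)=\deg x+\deg y,\qquad \deg(x+y)\le\max\{\deg x,\deg y\}.
\]

Let $Y$ be a 3-manifold, possibly disconnected, with a non-integral form $\omega$. Then $c_1(\ft)+[\omega]\ne0$ on each component, for every $\ft$. In the terminology of \cite{KM07} the perturbation is non-balanced, and there are no reducible critical points. Fix a metric and a small generic perturbation. There are finitely many critical points, in all spin$^c$ structures together. Let $C(Y)$ be the $\Lambda$-vector space which they span.

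In the differential, and in all the maps below, a solution of charge $e$ is counted with weight $T^e$. These counts converge in $\Lambda$, because a lower bound on charge is an upper bound on energy. Write $\HM(Y)$ for the homology of $C(Y)$. Each component of $Y$ gives an operator $U$ on it, and $\HM(Y_1\sqcup Y_2)=\HM(Y_1)\otimes\HM(Y_2)$.

We quote three results. The first two come from the compactness and gluing theory of \cite[Chapters VII and VIII]{KM07}, in its simplest case, where there are no reducibles. See \cite[\S\S2.5--2.6]{KM10}, \cite{Fr} and \cite{KLT} for the treatment of several ends.

\begin{fact}[Cobordisms]\label{f:cob}
Let $W$ be a cobordism from $Y$ to $Y'$ with no closed components, carrying a closed 2-form which near the boundary is pulled back from the given non-integral forms. Counting the isolated solutions on $W$ with cylindrical ends, in all spin$^c$ structures, gives a chain map $C(Y)\to C(Y')$.

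The induced map $m(W)$ on homology does not depend on the metric or the auxiliary perturbation. It is unchanged when the form is altered by $d\beta$, with $\beta$ supported in the interior. These maps respect composition and disjoint union, and they intertwine the $U$ operators of ends which lie in the same component of $W$.
\end{fact}

\begin{fact}[Traces]\label{f:trace}
Let $(X,Y,\ell,\omega)$ be a cut with $b^+(X)\ge2$, and let $W$ be $X$ cut open along $Y$. For $j\ge0$,
\[
\tr\big(U^j\,m(W)\big)=\sum_{\ft}\SW(X,\ft)\;T^{(c_1(\ft)+[\omega])^2},
\]
where $\ft$ runs over the spin$^c$ structures on $X$ of expected dimension $2j$.
\end{fact}

This is the gluing theorem applied to a neck $Y\times[-R,R]$ in $X$. For large $R$, the solutions on $X$ correspond to the solutions on $W$ which have the same limit at both ends, and charge is preserved. In characteristic two, the trace of a chain map equals its trace on homology.

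\begin{fact}[Connected sums {\cite[Proposition 6.7]{KLT}}]\label{f:sum}
Let $Y_1$ and $Y_2$ be connected, with non-integral forms which vanish near the points where the connected sum is taken. Let $V$ be the 3-handle cobordism from $Y_1\#Y_2$ to $Y_1\sqcup Y_2$. Then $C(Y_1\#Y_2)$ is chain homotopy equivalent to the mapping cone of $U_1-U_2$ on $C(Y_1)\otimes C(Y_2)$, by a map whose component in the quotient complex is induced by $V$. In particular, the image of
\[
m(V):\HM(Y_1\#Y_2)\to\HM(Y_1)\otimes\HM(Y_2)
\]
is the kernel of $U_1-U_2$.
\end{fact}

\subsection{Definition and algebraic properties}\label{ss:alg}

Let $\bX=(X,Y,\ell,\omega)$ be a cut, and let $W$ be $X$ cut open along $Y$. The operators $m(W)$ and $U$ on $\HM(Y)$ commute. From now on we extend scalars to $\overline\Lambda$.

\begin{defn}
The growth $\gr(\bX)$ is the largest degree of an eigenvalue of $m(W)$ on $\ker U\subset\HM(Y)$. It is $-\infty$ if there is no non-zero eigenvalue.
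\end{defn}

We use the following piece of linear algebra twice. If $m$ and $U$ commute on a finite-dimensional space, and the pair $(\lambda,0)$ is a joint eigenvalue on some subquotient, then there is a vector $v\neq0$ in the original space with $mv=\lambda v$ and $Uv=0$.

\begin{proof}[Proof of Property \ref{p:det}]
Write $\HM(Y)=H_0\oplus H_1$, with $U$ nilpotent on $H_0$ and invertible on $H_1$. Both summands are preserved by $m=m(W)$. We must be a little careful here, since with a non-exact perturbation $H_1$ need not vanish.

Only finitely many spin$^c$ structures on $X$ have non-zero invariant. By Fact \ref{f:trace}, there is a $j_0$ such that $\tr(U^jm)=0$ for $j\ge j_0$. The projection onto $H_1$ can be written as a polynomial in $U$ which is divisible by $U^{j_0}$. Hence $\tr(m|_{H_1})=0$, and
\[
\tr(m|_{H_0})=\sum_{\ft}\SW(X,\ft)\;T^{(c_1(\ft)+[\omega])^2},
\]
where the sum is over the spin$^c$ structures of dimension zero.

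These all have $c_1(\ft)^2=c^2$. By the hypothesis on $[\omega]$, the only ones which contribute to the exponent $(c+[\omega])^2$ are those with $c_1(\ft)=c$, and their total contribution is odd. So the trace has degree at least $(c+[\omega])^2$.

A trace is a sum of eigenvalues, so some eigenvalue $\lambda$ of $m|_{H_0}$ has degree at least $(c+[\omega])^2$. Since $U$ is nilpotent on $H_0$, this eigenvalue occurs on $\ker U$.
\end{proof}

\begin{proof}[Proof of Property \ref{p:sum}]
Let $W_1$, $W_2$ and $W$ be the cut-open manifolds of $\bX_1$, $\bX_2$ and $\bX_1\natural\bX_2$. Thus $W$ is obtained by removing from each $W_i$ a neighborhood of the arc $\ell_i$, and gluing along $S^2\times[0,1]$.

Follow $W$ by the cobordism $V$ of Fact \ref{f:sum}. The 3-handle caps off the tube $S^2\times[0,1]$ at its outgoing end. Sliding this cap back along the tube gives a diffeomorphism, rel boundary,
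\[
V\circ W\ \cong\ (W_1\sqcup W_2)\circ V .
\]
The sliding takes place near the arcs, where the 2-forms vanish. So Fact \ref{f:cob} gives
\[
m(V)\,m(W)=\big(m(W_1)\otimes m(W_2)\big)\,m(V),\qquad m(V)\,U=U_1\,m(V).
\]
By Fact \ref{f:sum}, $\ker(U_1-U_2)$ is therefore a quotient of $\HM(Y_1\#Y_2)$, on which $m(W)$ acts as $m(W_1)\otimes m(W_2)$ and $U$ acts as $U_1$.

Choose $v_i\ne0$ with $U_iv_i=0$ and $m(W_i)v_i=\lambda_iv_i$, where $\deg\lambda_i=\gr(\bX_i)$. (If either growth is $-\infty$ there is nothing to prove.) The vector $v_1\otimes v_2$ lies in $\ker(U_1-U_2)$, and has joint eigenvalue $(\lambda_1\lambda_2,0)$. Hence $\lambda_1\lambda_2$ is an eigenvalue of $m(W)$ on $\ker U$.
\end{proof}

\begin{rem}
The eigenvalue $\lambda_1\lambda_2$ occurs equally often in the kernel and in the cokernel of $U_1-U_2$. These two halves of the mapping cone cancel in the trace. This is the cancellation mentioned in \S\ref{ss:mot}.
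\end{rem}

\section{Growth is bounded by curvature}\label{sec:curv}

In this section we prove Property \ref{p:curv}. Let $(X,Y,\ell,\omega_0)$ be a cut. Fix any metric $g$ on $X$ and any form $\omega=\omega_0+d\beta$, and put
\[
\kappa=\frac1{32\pi^2}\int_X\sigma(g,\omega)^2 .
\]
We must show that every eigenvalue of $m(W)$ has degree at most $\kappa$.

For $N\ge3$ let $W^N$ be the composite of $N$ copies of $W$. On the middle $N-2$ copies use the metric and form pulled back from $g$ and $\omega$. On the first and last copies, in a way which does not depend on $N$, interpolate to the product metric and the form $\omega_0$ near $\partial W^N$. The form is interpolated by cutting off $\beta$.

Attach two cylindrical ends, each parametrized as $[-1,\infty)\times(\pm Y)$. The auxiliary perturbations needed for transversality can be supported in the ends \cite[\S24]{KM07}. We take them to vanish for $t\le1$, to equal the fixed perturbation of $Y$ for $t\ge2$, and to be bounded independently of $N$ in between. By Fact \ref{f:cob}, the resulting chain map induces $m(W)^N$ on homology.

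\begin{lem}\label{lem:charge}
There is a constant $C$, independent of $N$, such that every solution on this manifold which converges to critical points has charge at most $N\kappa+C$.
\end{lem}

\begin{proof}
We write $C$ for any constant which is independent of $N$ and of the solution. On an end, let $(B(t),\Psi(t))$ be the restriction of the solution to the slice at time $t$, and put $h(t)=\int_Y\langle D_B\Psi,\Psi\rangle$. By Lemma \ref{lem:ends}, on each end there is a $\tau\in[0,1]$ with
\begin{equation}\label{eq:ends}
|h(\tau)|\le C,\qquad \int_{[\tau,\infty)\times Y}\theta_A\wedge\theta_A\le C .
\end{equation}

Let $P$ be the compact region between these two slices. On $P$ the equations are exactly \eqref{eq:sw}. For a real self-dual form $\eta$, the eigenvalues of $\rho(i\eta)$ on positive spinors are $\pm\sqrt2\,|\eta|$. So the second equation gives
\[
|\theta_A^+|^2=\frac{|\Phi|^4}{8\pi^2},\qquad \tfrac12\rho(F^+_{A^t})=(\Phi\Phi^*)_0+\rho(\pi i\,\omega^+).
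\]
Substitute the last identity in the Weitzenb\"ock formula
\[
0=\nabla_A^*\nabla_A\Phi+\tfrac12\rho(F^+_{A^t})\Phi+\tfrac s4\Phi ,
\]
pair with $\Phi$, and integrate over $P$. The boundary terms are $\pm h(\tau)$, so
\[
\int_P\Big(\tfrac12|\Phi|^4-\tfrac14\sigma|\Phi|^2\Big)\le C .
\]
The integrand is at least $\frac14|\Phi|^4-\frac1{16}\sigma^2$. Therefore
\[
\int_P\theta_A\wedge\theta_A\ \le\ \int_P|\theta_A^+|^2\ =\ \frac1{8\pi^2}\int_P|\Phi|^4\ \le\ \frac1{32\pi^2}\int_P\sigma^2+C\ \le\ N\kappa+C .
\]
Adding the contributions \eqref{eq:ends} of the two ends proves the lemma.
\end{proof}

\begin{proof}[Proof of Property \ref{p:curv}]
By Lemma \ref{lem:charge}, the chain map of $W^N$ is given, in the basis of critical points, by a matrix whose entries have degree at most $N\kappa+C$. Every eigenvalue of this matrix then has degree at most $N\kappa+C$, as one sees by looking at a coordinate of largest degree in an eigenvector.

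If $\lambda$ is an eigenvalue of $m(W)$, then $\lambda^N$ is an eigenvalue of the induced map on homology, and hence of the matrix. So $N\deg\lambda\le N\kappa+C$ for all $N$, and $\deg\lambda\le\kappa$. Now take the infimum over $g$ and $\omega$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Say that a hypersurface $Y\subset X$ is \emph{good} if it is connected and non-separating, and the restriction $H^2(X)\to H^2(Y)$ is non-zero.

\begin{lem}\label{lem:good}
If $b_1(X)>0$ and $b^+(X)>0$, then some blow-up $X\#r\CPb$, with $r\ge0$, contains a good hypersurface.
\end{lem}

\begin{proof}
Choose a connected hypersurface $Y$ dual to a primitive integral class in $H^1(X)$. If $Y$ is not good, then $H_2(X\setminus Y;\R)\cong H^2(X,Y)$ maps onto $H^2(X)$. So there is a connected surface $F\subset X\setminus Y$ with $F^2>0$.

Blow up $F^2$ points of $F$. This gives a homologically non-trivial surface $F'$ of square zero, disjoint from $Y$. Tube $Y$ to the boundary $F'\times S^1$ of a neighborhood of $F'$, orienting the latter compatibly. The result is connected and homologous to $Y$, and it contains a parallel copy of $F'$. It is therefore good.
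\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We proceed in four steps of increasing generality.

\smallskip
\emph{Step 1.} Suppose that $k=l=0$, and that each $X_i$ has $b^+\ge2$, has $c_i$ as an odd basic class, and contains a good hypersurface $Y_i$. Write $a=\sum a_i$ with $a_i\in H^2(X_i)$.

Since $Y_i$ is good, the classes $a_i$ which are non-integral on $Y_i$ and satisfy the hypothesis of Property \ref{p:det} are dense in $H^2(X_i)$. By Lemma \ref{lem:basic}(1) it suffices to prove \eqref{eq:main} for these. Choose a loop $\ell_i$ meeting $Y_i$ once. Represent $a_i$ by a form $\omega_i$ which vanishes near $\ell_i$ and is pulled back from $Y_i$ on a collar. This gives cuts $\bX_i$.

Let $Z'$ be the manifold underlying $\bX_1\natural\cdots\natural\bX_n$. A circle sum is the result of attaching a 5-dimensional round 1-handle, and a round 1-handle is the union of a 1-handle and a 2-handle. So the circle sum of two manifolds is obtained from their connected sum by surgery on a loop in the class $[\ell_1]-[\ell_2]$, which is non-zero. By induction, $Z'$ is obtained from $Z$ by $n-1$ surgeries of the kind allowed in Lemma \ref{lem:surgery}, and these carry $a$ to $[\sum\omega_i]$.

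Applying Properties \ref{p:det}, \ref{p:sum} and \ref{p:curv} and then Lemma \ref{lem:surgery}, we get
\[
(c+a)^2=\sum_i(c_i+a_i)^2\le\sum_i\gr(\bX_i)\le\gr(\bX_1\natural\cdots\natural\bX_n)\le I(Z',a)\le I(Z,a).
\]

\smallskip
\emph{Step 2.} Now suppose only that $k=l=0$, and that each $X_i$ has $b_1>0$, has $b^+\ge2$, and has $c_i$ as an odd basic class. By the blow-up formula \cite{FS95}, $c_i\pm E$ is an odd basic class of $X_i\#\CPb$. So by Lemma \ref{lem:good}, Step 1 applies to some blow-up $\hat Z$ of $Z$, with the class $c+e$, where $e$ is the sum of the new exceptional classes. Then
\[
(c+a)^2=\big((c+e)+(a-e)\big)^2\le I(\hat Z,a-e)\le I(Z,a).
\]
The last inequality follows from Lemmas \ref{lem:surgery} and \ref{lem:basic}(3), because $\hat Z$ is obtained by surgeries on pairs of points from the disjoint union of $Z$ and copies of $\CPb$.

\smallskip
\emph{Step 3.} Keep the hypotheses of Step 2 on the $X_i$, but allow any $k$ and $l$. The blow-up formula lets us absorb the copies of $\CPb$ into $X_1$. Surgery on the core circles removes the copies of $S^1\times S^3$, and by Lemma \ref{lem:surgery} it does not increase the cost. So \eqref{eq:main} follows from Step 2.

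\smallskip
\emph{Step 4.} In general, let $\tilde X_i\to X_i$ be the covers provided by irregularity, of degrees $d_i$, and let $d$ be a common multiple of the $d_i$. Cover $X_i$ by $d/d_i$ copies of $\tilde X_i$, and cover each remaining summand by $d$ copies of itself. Each connected sum sphere has $d$ lifts on either side, and we match them arbitrarily.

Let $p:\tilde Z\to Z$ be a component of the resulting cover, and let $d'$ be its degree. Then $\tilde Z$ is a connected sum of copies of the $\tilde X_i$, of $\CPb$ and of $S^1\times S^3$, and Step 3 applies to $(\tilde Z,p^*c)$. With Lemma \ref{lem:basic}(2),
\[
d'(c+a)^2=(p^*c+p^*a)^2\le I(\tilde Z,p^*a)\le d'\,I(Z,a). \qedhere
\]
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The adjunction inequality}

\begin{proof}[Proof of Theorem \ref{thm:adj}]
Adding a trivial handle to a sphere, we may assume that $g\ge1$. Orient $\Sigma$ so that $c\cdot\Sigma\ge0$.

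Blow up $\Sigma^2$ points of $\Sigma$, replace $\Sigma$ by its proper transform, and add the new exceptional classes to $c$. Theorem \ref{thm:main} still applies, and $\Sigma^2+c\cdot\Sigma$ is unchanged. So we may assume that $\Sigma^2=0$. Put $b=2g-2$.

Give $\Sigma$ a metric of area 1 and constant scalar curvature $-4\pi b$. For $L>0$ choose a metric on $Z$ which contains the product region $\Sigma\times(\R/\Z)\times[0,L]$ around $\Sigma$, and which is independent of $L$ elsewhere. Let $y$ and $t$ be the last two coordinates, and fix $r>0$. Let $\omega$ be $\pm r\,dy\wedge dt$, multiplied by a function of $t$ which cuts it off within distance 1 of the ends of $[0,L]$. With the right choice of sign, $[\omega]=(rL+O(1))\,\Sigma$.

Away from the cutoff we have $|\omega^+|=r/\sqrt2$ on the product region, so $\sigma=4\pi(b+r)$ there. Inequality \eqref{eq:main} becomes
\[
2rL\,(c\cdot\Sigma)\le\tfrac12L\,(b+r)^2+O(1).
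\]
Letting $L\to\infty$ gives $c\cdot\Sigma\le(b+r)^2/4r$. If $b>0$ take $r=b$, and if $b=0$ let $r\to0$. In either case $c\cdot\Sigma\le b$.
\end{proof}

\subsection{Yamabe invariants and Einstein metrics}

\begin{proof}[Proof of Theorem \ref{thm:yamabe}]
A surface of general type with $b_1>0$ has $p_g=\chi(\mathcal O)-1+q\ge1$, so $b^+\ge3$. Hence each $(M_i,K_{M_i})$ is irregular. Put $K=\sum K_{M_i}$, so that $K^2=\sum c_1^2(M_i)>0$.

Fix a metric on $Z$ and average \eqref{eq:scal} over all choices of sign in $c=K+\sum\pm E_j$. This gives
\[
\frac1{32\pi^2}\int_Zs_-^2\ \ge\ (K^+)^2+\sum_j(E_j^+)^2\ \ge\ K^2 ,
\]
so $I(Z,0)\ge K^2$.

LeBrun \cite{L96} showed that the infimum of $\int s^2$ over metrics on $M_i$ is $32\pi^2c_1^2(M_i)$. Lemmas \ref{lem:surgery} and \ref{lem:basic}(3) then give $I(Z,0)\le K^2$. Thus $\inf\int_Zs_-^2=32\pi^2K^2$. When this infimum is positive, the Yamabe invariant is minus its square root (see \cite{IL}).

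For an Einstein metric, the Gauss--Bonnet and signature formulas give
\[
K^2-4(n-1+l)-k=2\chi(Z)+3\,\mathrm{sign}(Z)=\frac1{4\pi^2}\int_Z\Big(2|W^+|^2+\frac{s^2}{24}\Big)\ge\frac13K^2 .
\]
This proves the last statement.
\end{proof}

\subsection{Exotic structures}

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
Let $F$ be the torus fiber of the nucleus; its class is primitive. Let $X_1^r$ be the result of knot surgery on $F$ using the torus knot $T(2,2r+1)$. By \cite{FS98}, $X_1^r$ is homeomorphic to $X_1$, and its Seiberg--Witten polynomial is that of $X_1$ multiplied by the Alexander polynomial of the knot, evaluated at $e^{2F}$.

Reduce mod 2, and restrict attention to a line parallel to $F$ which contains an odd basic class. The Alexander polynomial has extreme terms $e^{\pm2rF}$. So $X_1^r$ has two odd basic classes which differ by $jF$ for some integer $j\ge4r$.

Let $Z^r$ be $Z$ with $X_1$ replaced by $X_1^r$, and let $q=c^2$, which does not depend on $r$. For an oriented 4-manifold $M$, let $B(M)$ be the set of integral classes modulo torsion which have square $q$ and satisfy \eqref{eq:scal} for every metric on $M$. This set is finite, since a single metric bounds both the self-dual and the anti-self-dual parts of its elements.

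So the largest divisibility of a non-zero difference of elements of $B(M)$ is a finite invariant of oriented diffeomorphism. By Theorem \ref{thm:main} it is at least $4r$ for $Z^r$. The $Z^r$ therefore represent infinitely many oriented diffeomorphism types, and hence infinitely many diffeomorphism types.
\end{proof}

\appendix

\section{An estimate on cylindrical ends}

In this appendix we prove the estimate \eqref{eq:ends}. It is a variant of the energy estimates of \cite[\S24.5]{KM07}.

Fix a Riemannian 3-manifold $Y$ and a closed 2-form on it. In temporal gauge, the equations \eqref{eq:sw} on a cylinder are the downward gradient flow of the Chern--Simons--Dirac functional $\mathcal L$ associated to this form. For any path $\gamma(t)=(B(t),\Psi(t))$, Stokes's theorem gives
\begin{equation}\label{eq:stokes}
2\mathcal L(\gamma(t_0))-2\mathcal L(\gamma(t_1))=-\pi^2\int_{[t_0,t_1]\times Y}\theta_A\wedge\theta_A\ +\ h(t_0)-h(t_1),
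\end{equation}
where $h=\int_Y\langle D_B\Psi,\Psi\rangle$.

The perturbed equation on an end has the form $\dot\gamma=-\grad\mathcal L-b(t,\gamma)$. Here $b=0$ for $t\le1$, and $b=\grad f$ for $t\ge2$. The function $f$ is a convergent sum of cylinder functions, and we choose it to be bounded. Tameness \cite[\S10.5]{KM07} gives a constant $\mu$ with
\begin{equation}\label{eq:tame}
\|b(t,(B,\Psi))\|_{L^2(Y)}\le\mu\,\big(1+\|\Psi\|_{L^2(Y)}\big).
\end{equation}

\begin{lem}\label{lem:ends}
There is a constant $C$, depending only on $Y$, its 2-form, $f$ and $\mu$, with the following property. For every solution on $[-1,\infty)\times Y$ which converges to a critical point, there is a $\tau\in[0,1]$ such that
\[
|h(\tau)|\le C\qquad\text{and}\qquad\int_{[\tau,\infty)\times Y}\theta_A\wedge\theta_A\le C .
\]
\end{lem}

\begin{proof}
Let $\chi(t)$ be a cutoff function supported in $(-1,3)$ and equal to 1 on $[0,2]$, and put $\nu(t)=\|\Psi(t)\|_{L^4(Y)}$. Apply the integrated Weitzenb\"ock formula to the compactly supported spinor $\chi^2\Phi$.

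The derivative of the cutoff contributes at most $C\int\chi^2\nu^2\,dt$. The scalar curvature and the 2-form contribute at most $C\int\chi^4\nu^2\,dt$. By \eqref{eq:tame}, the spinor part of $b$ contributes at most $C\int\chi^4(1+\nu)^2\,dt$, and its curvature part at most $C\int\chi^4(1+\nu)\nu^2\,dt$. Altogether,
\[
\|\nabla_A(\chi^2\Phi)\|^2_{L^2}+\tfrac12\int\chi^4\nu^4\,dt\ \le\ C\int\big(\chi^2\nu^2+\chi^4(1+\nu^3)\big)\,dt .
\]
Young's inequality absorbs the right side into the quartic term, at the price of a constant. So
\begin{equation}\label{eq:local}
\int_{[0,2]\times Y}\big(|\nabla_A\Phi|^2+|\Phi|^4\big)\le C .
\end{equation}
In particular $\int_0^1|h|\,dt\le C$, and we can choose $\tau\in[0,1]$ with $|h(\tau)|\le C$.

Along the solution,
\[
\frac{d\mathcal L}{dt}=-\|\grad\mathcal L\|^2-\langle\grad\mathcal L,b\rangle\le\tfrac14\|b\|^2 .
\]
By \eqref{eq:tame} and \eqref{eq:local}, $\mathcal L$ increases by at most $C$ between $t=\tau$ and $t=2$. For $t\ge2$ the function $\mathcal L+f$ is non-increasing, and $f$ is bounded. Hence
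\[
\mathcal L(\gamma(\tau))-\lim_{t\to\infty}\mathcal L(\gamma(t))\ge-C .
\]
Finally, the limit of $h$ is bounded because there are finitely many critical points. The second inequality of the lemma now follows from \eqref{eq:stokes}.
\end{proof}

\end{document}
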